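\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\OO{\mathcal O}
\def\X{\mathcal X}
\def\p{\mathfrak p}
\def\ts{\tilde s}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Non-Hermitian cocompact K\"ahler lattices]{Cocompact K\"ahler Lattices of Non-Hermitian Type and Non-Classical Flag Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p=8,10,12$, we show that $SO_0(p,4)$ contains a cocompact arithmetic lattice all of whose finite index subgroups are fundamental groups of smooth complex projective surfaces. This disproves the conjecture of Carlson and Toledo that cocompact lattices in simple Lie groups of non-Hermitian type are not K\"ahler groups. These groups have vanishing second Betti number, so they also disprove the conjecture that an infinite K\"ahler group has virtually positive second Betti number.

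The associated compact quotients of non-classical flag domains carry no nonzero closed positive $(1,1)$-current. Nevertheless, each of them receives a horizontal holomorphic map from a projective manifold that is an isomorphism on fundamental groups. The proof combines a family of surfaces with real multiplication by $\mathbb Q(\sqrt5)$, the Torelli theorem for K3 surfaces, and a presentation of anisotropic orthogonal groups obtained from strong approximation.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $G_\R$ be a connected noncompact simple Lie group with finite center, $K$ a maximal compact subgroup, and $D=G_\R/V$ a flag domain. A torsion-free cocompact lattice $\Gamma\subset G_\R$ is the fundamental group of the compact complex manifold $X=\Gamma\backslash D$. When $D$ is non-classical, $X$ is not algebraic \cite{GRT} and not K\"ahler \cite{CT14}. Liu and Shen showed that it does not even carry a nonzero closed positive $(1,1)$-current \cite{LS}.

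One may ask whether this failure can be seen in the group $\Gamma$. A group is called \emph{K\"ahler} if it is the fundamental group of a compact K\"ahler manifold. If $G_\R$ is of Hermitian type, then $\Gamma$ is K\"ahler, because $\Gamma\backslash G_\R/K$ is projective. The converse was proposed in \cite{CT89}.

\begin{conjecture*}[Carlson--Toledo]
If a cocompact lattice in $G_\R$ is a K\"ahler group, then $G_\R$ is of Hermitian type.
\end{conjecture*}

We prove that the conjecture is false.

\begin{theorem}[Theorem~\ref{main}]\label{intro main}
For $p\in\{8,10,12\}$, the group $SO_0(p,4)$ contains a cocompact arithmetic lattice $\Gamma_p$ such that every finite index subgroup of $\Gamma_p$ is the fundamental group of a smooth complex projective surface.
\end{theorem}

The lattice is explicit. Let $\tau=(1+\sqrt5)/2$, and let $L_r$ be the free $\Z[\tau]$-module with basis $\delta_1,\dots,\delta_r$ and symmetric form
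\begin{equation}\label{gram}
(\delta_i,\delta_j)=2,\ \tau,\ 1,\ 0\qquad\text{for}\qquad |i-j|=0,\ 1,\ 2,\ \geq3 .
\end{equation}
Let $s_i$ be the reflection in $\delta_i$. Then $\Gamma_p$ is the subgroup of determinant one in the group generated by $s_1,\dots,s_{p+4}$ acting on $L_{p+4}$.

Carlson and Toledo proved their conjecture for $SO(n,1)$ \cite{CT89}, and Carlson and Hern\'andez proved it for $F_4^{-20}$ \cite{CH}. Simpson proved it for all groups without a compact Cartan subgroup \cite{Sim}. What remains are groups that act on flag domains, in particular the families $SO(2a,b)$ and $Sp(a,b)$. A preprint of Klingler \cite{Kli} asserts the conjecture in real rank at least $20$. Our examples have real rank $4$, and we do not settle the case of $Sp(n,1)$.

The proof of Theorem~\ref{intro main} has an algebraic part and a geometric part. The algebraic part is a presentation.

\begin{proposition}[Proposition~\ref{presentation}]
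For $r=12,14,16$, the group generated by $s_1,\dots,s_r$ is defined by the relations that hold among eight consecutive generators $s_{2j+1},\dots,s_{2j+8}$, together with $s_is_j=s_js_i$ for $|i-j|\geq4$.
\end{proposition}

A cocompact lattice contains no unipotent elements other than the identity, so relations of Steinberg type are not available. We use instead a complex whose vertices are vectors of a fixed norm. Strong approximation shows that it is simply connected once the real rank is at least three. The argument is modeled on work of Kneser \cite{Kne} and Ebeling \cite{Ebe} on generation by reflections over $\Z$.

The geometric part realizes these relations. We consider the surfaces
$$
y^2+t^5-5a(x)t^3+5a(x)^2t+P(x)=0,\qquad \deg a\leq2,\quad \deg P=m .
$$
Their second homology is $L_{2m-2}$, and for $6\leq m\leq9$ the monodromy group is generated by the $s_i$. The conjugate of \eqref{gram} is definite, so every degeneration has monodromy of finite order. We pass to a finite cover of the parameter space and compactify it. For $m=5$ the surfaces are open subsets of K3 surfaces, and the Torelli theorem shows that the compactification has the fundamental group of a compact Shimura variety. Degenerations transport its relations to each block of eight generators. For $m=7,8,9$, the presentation then identifies the fundamental group with the monodromy group.

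The quintic in $t$ is a Dickson polynomial. Its use to produce real multiplication goes back to Tautz, Top and Verberkmoes for curves \cite{TTV}, and is due to van Geemen and Sch\"utt for K3 surfaces \cite{vGS}. The appearance of noncrystallographic reflection groups in subfamilies of deformations of singularities is known from Shcherbak \cite{Shc}. L\"onne computed the fundamental groups of the analogous discriminant complements for Weierstrass fibrations \cite{Lon}. Before compactification, monodromy representations typically have large kernels \cite{CT99}.

We give two applications. A second conjecture, attributed to Carlson and Toledo, says that an infinite K\"ahler group has a finite index subgroup with $b_2>0$. Partial results were obtained in \cite{Rez,KKM}.

\begin{corollary}[Corollary~\ref{betti}]
Every finite index subgroup of the infinite K\"ahler group $\Gamma_p$ has $b_1=b_2=b_3=0$.
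\end{corollary}

The other application returns to flag domains. Let
$$D=SO_0(p,4)/(SO(p)\times U(2))$$
be the non-classical period domain with Hodge numbers $(2,p,2)$.

\begin{corollary}[Corollary~\ref{flag}]
For every torsion-free subgroup $\Gamma\subset\Gamma_p$ of finite index, there are a projective manifold $Y$ and a horizontal holomorphic map $Y\to\Gamma\backslash D$ inducing an isomorphism of fundamental groups.
\end{corollary}

Thus the obstructions of \cite{GRT,CT14,LS} do not come from the fundamental group, even for compact quotients of non-Hermitian type.

Section~\ref{sec lattices} fixes the notation for quadratic lattices and states the algebraic results. Section~\ref{sec family} computes the monodromy of the family, and Section~\ref{sec boundary} describes the effect of compactification. Section~\ref{sec K3} treats the case $m=5$. The main theorem and its applications are proved in Section~\ref{sec main}. Appendix~\ref{appendix}, which uses no geometry, proves the algebraic results.

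\section{Quadratic lattices and reflection groups}\label{sec lattices}

Put $R=\Z[\tau]$ and $F=\mathbb Q(\sqrt5)\subset\R$, and let $\sigma$ be the other real embedding of $F$. An \emph{$R$-lattice} is a free $R$-module $L$ of finite rank with a quadratic form $q:L\to R$ that is positive definite under $\sigma$. We write $(x,y)=q(x+y)-q(x)-q(y)$, and $L^*$ for the dual lattice. Signatures refer to the inclusion $F\subset\R$. Every sublattice is nondegenerate.

A \emph{root} is a vector $\delta\in L$ with $q(\delta)=1$. Its reflection is $s_\delta(x)=x-(x,\delta)\delta$. Let $\Gamma(L)$ be the group of isometries $g$ that satisfy $(g-1)L^*\subset L$ and preserve the orientation of maximal negative definite subspaces. It contains all $s_\delta$. Since $q$ is anisotropic over $F$, it is a cocompact arithmetic lattice in $O(L\otimes_R\R)$ \cite[Chapter~4]{PR}. If $M\subset L$ is a primitive sublattice, then $L^*\to M^*$ is surjective. Hence $\Gamma(M)$ is the pointwise stabilizer of $M^\perp$ in $\Gamma(L)$.

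Let $\zeta=e^{2\pi i/5}$ and $\OO=\Z[\zeta]$. Setting $\delta_{2j-1}=e_j$ and $\delta_{2j}=e^{\pi i/5}e_j$ identifies $L_{2n}$ with $\OO e_1\oplus\dots\oplus\OO e_n$, where
\begin{equation}\label{herm}
(\xi e_j,\eta e_j)=2\operatorname{Re}(\xi\bar\eta),\qquad
(\xi e_j,\eta e_{j+1})=2\operatorname{Re}(\kappa\xi\bar\eta),\qquad
\kappa=\frac1{1-\bar\zeta},
\end{equation}
and nonconsecutive summands are orthogonal. Projection to $L_{2j-2}^\perp$ multiplies the form on $\OO e_j$ by a number $d_j$, with $d_1=1$ and $d_{j+1}=1-|\kappa|^2/d_j$. As $|\kappa|^2=\tau/\sqrt5$, we get
\begin{equation}\label{pivots}
(d_1,\dots,d_8)=\Bigl(1,\ \frac1{\sqrt5\,\tau},\ -\tau,\ \frac{2\tau}{\sqrt5},\ \frac12,\ -\frac1{\sqrt5},\ \tau^2,\ \frac\tau{\sqrt5}\Bigr).
\end{equation}
All $\sigma(d_j)$ are positive, so $L_r$ is an $R$-lattice for $r\leq16$. The signatures of $L_6,L_8,L_{12},L_{14},L_{16}$ are
$$(4,2),\quad(6,2),\quad(8,4),\quad(10,4),\quad(12,4).$$
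Up to units, the determinants of $L_2,L_4,L_6,L_8$ are $\sqrt5,\ 1,\ \sqrt5,\ 4$.

The next two propositions are proved in Appendix~\ref{appendix}.

\begin{proposition}\label{generation}
For $6\leq r\leq16$, the group $\Gamma(L_r)$ is generated by $s_1,\dots,s_r$.
\end{proposition}

\begin{proposition}\label{presentation}
Let $r\in\{12,14,16\}$. Let $G$ be a group generated by $\ts_1,\dots,\ts_r$, and let $\rho:G\to\Gamma(L_r)$ be a homomorphism with $\rho(\ts_i)=s_i$. Assume that:
\begin{enumerate}
\item[(i)] $\rho$ is injective on $\langle\ts_{2j+1},\dots,\ts_{2j+8}\rangle$ for $0\leq2j\leq r-8$;
\item[(ii)] $\ts_i$ and $\ts_j$ commute for $|i-j|\geq4$.
\end{enumerate}
Then $\rho$ is an isomorphism.
\end{proposition}

We also need an elementary fact.

\begin{lemma}\label{no complement}
An element of $\Gamma(L_{10})$ that fixes $L_8$ pointwise is trivial.
\end{lemma}

\begin{proof}
Such an element $g$ lies in $\Gamma(M)$, where $M=L_8^\perp$ is a free $\OO$-module of rank one. Let $e_5'$ be the projection of $e_5$ to $M\otimes F$. The vectors of $M$ have the form $\xi e_5'$ with $\xi\in\OO$, and $q(\xi e_5')=|\xi|^2/2$. Since $2$ is prime in $\OO$, it divides $\xi$. Thus $M$ is $L_2$ with its form multiplied by an element of $2R$.

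It follows that $\frac12M\subset M^*$, so $g\equiv1$ modulo $2M$. The isometries of $L_2=\OO$ are $\xi\mapsto\pm\zeta^k\xi$ and $\xi\mapsto\pm\zeta^k\bar\xi$, and only $\pm1$ are trivial modulo $2$. Finally, $-1\notin\Gamma(M)$, because $\sqrt5$ divides $\det M$.
\end{proof}

\section{Monodromy of a family of affine surfaces}\label{sec family}

Put $\varphi(t,a)=t^5-5at^3+5a^2t$, so that $\varphi(u+u',uu')=u^5+u'^5$. For a pair of polynomials $b=(a,P)$ in $x$, let
$$
g_b(t,x)=\varphi(t,a(x))+P(x),\qquad S_b=\{y^2+g_b(t,x)=0\}\subset\C^3 .
$$
For $6\leq m\leq9$, let $B_m$ be the affine space of pairs with $\deg a\leq2$ and $P$ monic of degree $m$. Let $B_5$ be the set of pairs with $\deg a\leq2$, $\deg P\leq5$ and $p_5^2\neq4a_2^5$. Here $a_2$ and $p_5$ are the coefficients of $x^2$ in $a$ and of $x^5$ in $P$.

Give $x$ and $t$ the weights $5$ and $m$. The top part $g_b^0$ of $g_b$ is $t^5+x^m$ for $m\geq6$, and $\varphi(t,a_2x^2)+p_5x^5$ for $m=5$. It has an isolated critical point. Hence the critical scheme of $g_b$ is finite and flat of degree $4(m-1)$ over $B_m$. The set
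$$U_m=\{b\in B_m: S_b\text{ is smooth}\}$$
is the complement of a hypersurface. Over it the $S_b$ form a fiber bundle whose fiber is the Milnor fiber of $y^2+t^5+x^m$. Let $\rho$ be the monodromy representation of $\pi_1(U_m)$ on $H_2(S_b,\Z)$.

\subsection{Vanishing cycles}
The monic polynomials $P$ with simple roots, with $a=0$, form a subspace of $U_m$ whose fundamental group is the braid group. Choose a base point $b_0$ there, and a chain of arcs $\beta_1,\dots,\beta_{m-1}$ joining successive roots. The automorphism $t\mapsto\zeta t$ makes $H_2(S_{b_0},\Z)$ an $\OO$-module. Define $\tr:R\to\Z$ by $\tr(k+l\tau)=k$. It is a combination of the two real embeddings with positive coefficients.

\begin{lemma}\label{homology}
There is an isomorphism of $\OO$-modules $H_2(S_{b_0},\Z)\simeq L_{2m-2}$ under which the intersection form is $-\tr(\ ,\ )$, and $\OO e_j$ is the lattice of cycles that vanish when $\beta_j$ is contracted.
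\end{lemma}

\begin{proof}
By the Sebastiani--Thom theorem \cite[Chapter~2]{AGV}, the homology is $A_4\otimes A_{m-1}$, and its Seifert form is the tensor product of the Seifert forms. Identify $A_4$ with $\OO$, with simple roots $1,\zeta,\zeta^2,\zeta^3$. Its Seifert form $\Sigma$ is $\zeta$-invariant, with $\Sigma(1,1)=1$, $\Sigma(1,\zeta)=-1$ and $\Sigma(1,\zeta^k)=0$ for $k=2,3,4$. Evaluation on powers of $\zeta$ gives
$$
\Sigma(\xi,\eta)+\Sigma(\eta,\xi)=\tr\bigl(2\operatorname{Re}\xi\bar\eta\bigr),\qquad
\Sigma(\xi,\eta)=\tr\bigl(2\operatorname{Re}\kappa\xi\bar\eta\bigr).
$$
The negative of the intersection form is the first pairing on each copy of $A_4$. Between consecutive copies it is $\Sigma$, up to sign and transposition. Since $\bar\kappa=-\bar\zeta\kappa$, we obtain \eqref{herm} after multiplying the generators by roots of unity.
\end{proof}

Let $\beta$ be a simple arc joining two roots. Contracting it gives a polynomial $Q$ with one double root. Consider the pairs $(a,P)$ near $(0,Q)$ with $a$ constant and $P$ monic, and let $c$ be the critical value of $P$ near $0$. Near the singular point the surface has the equation
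$$y^2+x'^2+\varphi(t,a)+c=0,$$
so the discriminant is $c^2=4a^5$. Let $\Lambda_\beta\subset\pi_1(U_m,b_0)$ be the image of the local fundamental group of its complement. This group contains the half twist along $\beta$, and it is generated by the two meridians in a slice $a=\mathrm{const}\neq0$. The braid group permutes the $\Lambda_\beta$ transitively by conjugation. Put $\Lambda_j=\Lambda_{\beta_j}$.

\begin{lemma}\label{local groups}
\begin{enumerate}
\item[(i)] $\rho(\Lambda_j)=\langle s_{2j-1},s_{2j}\rangle$.
\item[(ii)] $\Lambda_j$ and $\Lambda_k$ commute for $|j-k|\geq2$.
\item[(iii)] For $m\geq6$, the groups $\Lambda_1,\dots,\Lambda_{m-1}$ generate $\pi_1(U_m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Picard--Lefschetz formula, $\Lambda_j$ acts through the Weyl group of $\OO e_j=A_4$, as the monodromy group of the five roots of $\varphi(t,a)+c$. These roots are $\zeta^ku+\zeta^{-k}u'$, where $uu'=a$ and $u^5+u'^5=-c$. The monodromy group is therefore the dihedral group of order $10$ containing the five-cycle $\zeta$.

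For $\delta=\zeta^ke_j$, the vectors $\delta$ and $\tau\delta$ are orthogonal roots of $A_4$, and
$$
(x,\delta)\delta=\tr(x,\delta)\,\delta+\tr(x,\tau\delta)\,\tau\delta .
$$
Thus $s_\delta$ is the product of the corresponding two transpositions, and it inverts the five-cycle. These are the five reflections of the dihedral group, which proves (i).

For (ii), contract both arcs. With $a\neq0$ fixed and small, the two critical values are independent coordinates, and the local complement of the discriminant is a product.

For (iii), write $P=P_0+c$, where $c$ is the constant term. The discriminant is defined by a reduced polynomial that is monic in $c$, say of degree $k$. By Zariski's theorem, a $c$-line meeting it in $k$ distinct points carries all of $\pi_1(U_m)$. We have
$$
\partial_t\varphi=5(t^2-\tau^2a)(t^2-\tau^{-2}a),\qquad
\varphi(\tau s,s^2)=\varphi(-\tau^{-1}s,s^2)=-2s^5 .
$$
Hence the critical points of $g_b$ with $a(x)\neq0$ occur in pairs with the same critical value. For general $b$ there are no others, so $k\leq2(m-1)$.

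Equality holds on the line where $a\neq0$ is a small constant and $P_0$ has $m-1$ distinct critical values. The loops in this line lie in the group generated by the $\Lambda_\beta$. Since the $\Lambda_j$ contain generators of the braid group, they generate every $\Lambda_\beta$.
\end{proof}

By Proposition~\ref{generation}, $\rho(\pi_1(U_m))=\Gamma(L_{2m-2})$ for $m\geq6$.

\subsection{Raising the degree}
For $5\leq m\leq8$, define a morphism $\Phi:U_m\times\C\to B_{m+1}$ by
$$
\Phi(b,\epsilon)=\bigl(\epsilon^{2m}a(\epsilon^{-5}x),\ \epsilon^{5m}P(\epsilon^{-5}x)+x^{m+1}\bigr).
$$
At $\epsilon=0$ we obtain the polynomial $g_b^0+x^{m+1}$, whose surface is singular only at the origin. For $m=5$ this is seen by writing it as $x^5(\varphi(t/x,a_2)+p_5+x)$. For $\epsilon\neq0$, the substitution $x=\epsilon^5x'$, $t=\epsilon^mt'$ gives
$$
g_{\Phi(b,\epsilon)}=\epsilon^{5m}\bigl(g_b(t',x')+x\,x'^m\bigr).
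$$
Where $|x|$ is small, the last term is a small perturbation of the top part of $g_b$. So for small $\epsilon\neq0$, locally uniformly in $b$, the surface $S_{\Phi(b,\epsilon)}$ is smooth, and its part near the origin is a copy of $S_b$.

Choosing a small continuous function $\epsilon(b)>0$, we obtain a homomorphism
$$\phi:\pi_1(U_m)\longrightarrow\pi_1(U_{m+1}).$$
On the slice $a=0$ the map adds one distant root. We choose base points and arcs compatibly with this. The inclusion of surfaces then induces the inclusion $L_{2m-2}\subset L_{2m}$, which is $\phi$-equivariant. In particular, for $m=5$ too, the monodromy consists of $R$-linear isometries. The map $\Phi$ preserves the slices with constant $a$ and the local models above, so $\phi(\Lambda_j)=\Lambda_j$ for $j\leq m-1$.

\begin{lemma}\label{kernels}
If $\rho(\gamma)=1$, then $\rho(\phi(\gamma))=1$.
\end{lemma}

\begin{proof}
The element $\rho(\phi(\gamma))\in\Gamma(L_{2m})$ fixes $L_{2m-2}$ pointwise. For $m=5$, apply Lemma~\ref{no complement}. For $m\geq6$, Lemma~\ref{local groups} shows that it lies in $\langle s_1,\dots,s_{2m-2}\rangle$, so it also fixes $L_{2m-2}^\perp$.
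\end{proof}

\subsection{Hodge structures}
The intersection form of $S_b$ is nondegenerate. Hence $H^2(S_b,\mathbb Q)$ is pure of weight two, and it is the orthogonal complement of the boundary curves in a smooth compactification. The boundary supports an ample divisor, so we obtain a polarized variation of Hodge structure on $U_m$.

The flat endomorphism $\tau$ equals $1+\zeta+\zeta^{-1}$ at $b_0$, where it preserves the Hodge decomposition. By the theorem of the fixed part \cite{Sch}, it does so everywhere. The real variation therefore splits into two eigenspaces. The one belonging to $\sigma$ is negative definite, hence of type $(1,1)$. The other, denoted $\mathbb V_m$, has fiber $L_{2m-2}\otimes_R\R$. By \eqref{pivots}, its Hodge numbers are
\begin{equation}\label{hodge numbers}
(1,6,1)\quad\text{for }m=5,\qquad (2,\,2m-6,\,2)\quad\text{for }m=7,8,9 .
\end{equation}

\section{Fundamental groups of compactifications}\label{sec boundary}

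A \emph{boundary loop} in $U_m$ is the image of a small circle under a holomorphic map from a punctured disc to $U_m$ whose coordinates are meromorphic at the center. Its monodromy is quasi-unipotent by Borel's lemma \cite[Lemma~4.5]{Sch}. The monodromy is also semisimple, since it is $R$-linear and preserves a form that is definite under $\sigma$. Therefore \emph{every boundary loop has monodromy of finite order}.

Let $\Pi_m$ be the quotient of $\pi_1(U_m)$ by the normal subgroup generated by all boundary loops with trivial monodromy. The representation $\rho$ factors through $\Pi_m$.

\begin{lemma}\label{compactify}
Let $\Gamma$ be a torsion-free finite index subgroup of $\rho(\Pi_m)$. Let $U_\Gamma\to U_m$ be the corresponding finite \'etale cover, and let $Y$ be a smooth projective compactification of $U_\Gamma$. Then $\pi_1(Y)$ is the preimage of $\Gamma$ in $\Pi_m$.
\end{lemma}

\begin{proof}
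The surjection $\pi_1(U_\Gamma)\to\pi_1(Y)$ has kernel normally generated by the meridians of the boundary divisors. They project to boundary loops. Their monodromy has finite order and lies in $\Gamma$, so it is trivial. Conversely, every conjugate of a boundary loop with trivial monodromy lifts to $U_\Gamma$. The lifted punctured disc extends to a disc in $Y$, because $Y$ is proper.
\end{proof}

\begin{lemma}\label{functorial}
The map $\phi$ induces a homomorphism $\Pi_m\to\Pi_{m+1}$.
\end{lemma}

\begin{proof}
Pull back an equation of the discriminant of $B_{m+1}$ by $\Phi$. The result has the form $\epsilon^kh(b,\epsilon)$, where $h$ is regular and $h(b,0)$ has no zero on $U_m$. Let $\mu\in\pi_1(U_{m+1})$ be the image of a small circle in the $\epsilon$-line. It is a boundary loop, and it commutes with the image of $\phi$.

Let $\gamma$ be a boundary loop with $\rho(\gamma)=1$, given by $s\mapsto b(s)$. For large $n$ and small $s\neq0$, the function $h(b(s),\epsilon)$ has no zero with $|\epsilon|\leq|s|^n$. Hence $s\mapsto\Phi(b(s),s^n)$ defines a boundary loop in the class of $\phi(\gamma)\mu^n$. Take $n$ divisible by the order of $\rho(\mu)$. By Lemma~\ref{kernels}, both $\phi(\gamma)\mu^n$ and $\mu^n$ have trivial monodromy. Both are trivial in $\Pi_{m+1}$, and so is $\phi(\gamma)$.
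\end{proof}

\section{K3 surfaces and the relations in rank eight}\label{sec K3}

For $b\in U_5$, the equation $g_b=0$ defines a smooth plane quintic $C_b$ that is transverse to the line at infinity $\ell$. Let $Z_b$ be the minimal resolution of the double plane branched along $C_b\cup\ell$. These are the K3 surfaces associated with a quintic and a line; see \cite{Laz}. They form a smooth projective family over $U_5$. The complement of $S_b$ in $Z_b$ consists of six rational curves, and $H^2(Z_b,\mathbb Q)$ is the orthogonal sum of their span and $H_2(S_b,\mathbb Q)$.

Use homogeneous coordinates $(t:x:z)$, and put $o=(1:0:0)\in\ell$. The polar quartic of $C_b$ with respect to $o$ is
$$5(t^2-\tau^2a)(t^2-\tau^{-2}a),$$
a product of two quadratic forms.

\begin{lemma}\label{polar}
For general $b\in U_5$, no other point of $\ell$ has this property.
\end{lemma}

\begin{proof}
Regard $a$ and $P$ as binary forms in $x,z$, and fix $a$ with $a_x\neq0$. The polar with respect to $(\alpha:1:0)$ is
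$$
5\alpha t^4-5a_xt^3-15\alpha at^2+10aa_xt+5\alpha a^2+P_x .
$$
Here $P_x$ ranges over the five-dimensional space of binary quartics.

Suppose that $\alpha\neq0$ and that the polar equals $5\alpha(t^2+l_1t+q_1)(t^2+l_2t+q_2)$. Then $l_1+l_2$, $q_1+q_2+l_1l_2$ and $l_1q_2+l_2q_1$ are determined by $a$ and $\alpha$. If $l_1\neq l_2$, the linear form $l_1$ determines both factors. If $l_1=l_2$, the quadratic form $q_1$ does. As $\alpha$ varies, $P_x$ therefore stays in a set of dimension at most four.

If $\alpha=0$, a factorization has the form $(t^2+l_2t+q_2)(-5a_xt+q_1)$ with $q_1=5a_xl_2$. Then $a_x$ divides $P_x$, which fails for general $P$.
\end{proof}

\begin{proposition}\label{K3}
The monodromy representation is injective on $\Pi_5$.
\end{proposition}

\begin{proof}
The monodromy group lies in $O(L_8)$ and contains $\Gamma(L_8)$, by Lemma~\ref{local groups} and Proposition~\ref{generation}. Choose a torsion-free subgroup $\Gamma$ of finite index in it. By \eqref{hodge numbers}, we have a period map
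$$\mathscr P:U_\Gamma\longrightarrow\Gamma\backslash\mathcal D,$$
where $\mathcal D$ is the six-dimensional Hermitian symmetric domain of $SO_0(6,2)$. The target is a projective manifold, and $\mathscr P$ is algebraic \cite{Bor}. We determine its general fiber.

The connected three-dimensional group $\mathsf B$ of transformations
$$
(t,x,y)\longmapsto(\nu^2t,\ \lambda x+\lambda',\ \nu^5y),\qquad \nu,\lambda\in\C^*,\ \lambda'\in\C,
$$
acts on $U_5$ and on the family. Thus $\mathscr P$ is constant on each component of the preimage of an orbit.

Conversely, let $u,u'\in U_\Gamma$ have the same image under $\mathscr P$. Let $b,b'\in U_5$ be their projections, and assume that $b$ is general in the sense of Lemma~\ref{polar}. There is a path from $u$ to $u'$ whose parallel transport matches the period lines. This transport is a Hodge isometry $H^2(Z_b,\Z)\to H^2(Z_{b'},\Z)$, and it preserves a relatively ample class. By the global Torelli theorem \cite[Chapter~7]{Huy}, it is induced by an isomorphism $\psi:Z_b\to Z_{b'}$.

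This isomorphism preserves the pullback of the class of a line. It therefore covers a projective transformation that carries $C_b$ to $C_{b'}$ and preserves $\ell$. By Lemma~\ref{polar}, the transformation fixes $o$. It thus has the form
$$x\mapsto\lambda x+\lambda',\qquad t\mapsto\nu^2t+l(x),$$
with $\deg l\leq1$. Neither $g_b$ nor $g_{b'}$ contains a term in $t^4$, so $l=0$. After choosing the sign of $\nu$, we get $\psi\in\mathsf B$.

A path from $1$ to $\psi$ in $\mathsf B$ gives a second path from $b$ to $b'$ with the same parallel transport. Its lift starting at $u$ must end at $u'$. Hence the fiber through $u$ is a connected finite cover of the orbit $\mathsf Bb$. It is dominated by a connected finite \'etale cover of $\mathsf B\simeq\C\times(\C^*)^2$, so it is unirational. It has dimension at most three, and $\dim U_5=9$, so $\mathscr P$ is dominant.

Choose a smooth projective compactification $Y$ of $U_\Gamma$ to which $\mathscr P$ extends. A surjective morphism of smooth projective varieties with rationally connected general fiber induces an isomorphism of fundamental groups \cite[Theorem~5.2]{Kol}. Hence $\pi_1(Y)\to\Gamma$ is an isomorphism. By Lemma~\ref{compactify}, the kernel of $\rho$ on $\Pi_5$ is trivial.
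\end{proof}

\section{K\"ahler lattices and flag domain quotients}\label{sec main}

\begin{theorem}\label{main}
For $m=7,8,9$, the monodromy $\rho:\Pi_m\to\Gamma(L_{2m-2})$ is an isomorphism. Every finite index subgroup of $\Gamma(L_{2m-2})$ is the fundamental group of a smooth complex projective surface.
\end{theorem}

\begin{proof}
Let $\bar\Lambda_j$ be the image of $\Lambda_j$ in $\Pi_m$. By Lemma~\ref{functorial}, the subgroup $\langle\bar\Lambda_1,\dots,\bar\Lambda_4\rangle$ lies in the image of $\Pi_5\to\Pi_m$. If an element of this image has trivial monodromy, then any preimage in $\Pi_5$ acts trivially on $L_8$, and is trivial by Proposition~\ref{K3}. So $\rho$ is injective on this subgroup. Conjugating by a braid, we see that it is injective on each $\langle\bar\Lambda_{j+1},\dots,\bar\Lambda_{j+4}\rangle$.

In particular, $\bar\Lambda_j$ is generated by the unique lifts $\ts_{2j-1},\ts_{2j}$ of $s_{2j-1},s_{2j}$ that it contains. By Lemma~\ref{local groups}, the $\ts_i$ generate $\Pi_m$ and satisfy both hypotheses of Proposition~\ref{presentation}. Thus $\rho$ is an isomorphism.

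By Lemma~\ref{compactify}, each torsion-free subgroup $\Gamma$ of finite index is the fundamental group of a projective manifold $Y$. To allow torsion, take $\Gamma$ normal with quotient $Q$, and choose the compactification $Y$ to be $Q$-equivariant. By Serre's construction, $Q$ acts freely on some simply connected projective manifold $Y'$; see \cite[Chapter~1]{ABCKT}. The open subset $(U_\Gamma\times Y')/Q$ of $(Y\times Y')/Q$ has fundamental group $\pi_1(U_m)$. By Lemma~\ref{compactify}, the projective manifold $(Y\times Y')/Q$ has fundamental group $\Pi_m$. Its finite covers realize all finite index subgroups, and the Lefschetz hyperplane theorem reduces the dimension to two.
\end{proof}

Theorem~\ref{intro main} follows, with $p=2m-6$ and $\Gamma_p=\Gamma(L_{p+4})\cap SO_0(p,4)$.

\begin{corollary}\label{betti}
If $\Gamma\subset\Gamma_p$ has finite index, then $H^i(\Gamma,\R)=0$ for $i=1,2,3$.
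\end{corollary}

\begin{proof}
By transfer, we may assume that $\Gamma$ is torsion-free. A nontrivial irreducible unitary representation of a simple Lie group has no relative Lie algebra cohomology in degrees below the real rank. By Matsushima's formula, $H^i(\Gamma,\R)$ for $i<4$ is therefore the cohomology of the compact dual \cite[Chapters~V and~VII]{BW}. The compact dual is the Grassmannian of oriented four-planes in $\R^{p+4}$. Its real cohomology is generated by Pontryagin and Euler classes, all of degree at least four.
\end{proof}

\begin{corollary}\label{flag}
Let $\Gamma\subset\Gamma_p$ be torsion-free of finite index, and let $D=SO_0(p,4)/(SO(p)\times U(2))$. There are a projective manifold $Y$ and a horizontal holomorphic map $Y\to\Gamma\backslash D$ inducing an isomorphism of fundamental groups.
\end{corollary}

\begin{proof}
Take a smooth projective compactification $Y$ of $U_\Gamma$ with normal crossing boundary. By \eqref{hodge numbers}, $\mathbb V_m$ has a period map $U_\Gamma\to\Gamma\backslash D$. Its local monodromies at the boundary are trivial, so it extends to $Y$ \cite[\S4]{Sch}. Since $D$ is simply connected, the induced map on fundamental groups is the isomorphism $\rho:\pi_1(Y)\to\Gamma$.
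\end{proof}

\appendix

\section{Proofs of Propositions~\ref{generation} and~\ref{presentation}}\label{appendix}

We enlarge the lattice by one root at a time. At each step the group acts on a two-dimensional complex. Connectedness of this complex gives generators, and simple connectedness gives relations.

\subsection{A complex of vectors}
Let $L$ be an $R$-lattice and $\p$ a prime of $R$, with completions $R_\p$ and $L_\p$. Every residue field of $R$ has at least four elements. The sign $\equiv$ denotes congruence modulo $\p$. The \emph{$\p$-rank} of $L$ is the rank of the bilinear form on $L/\p L$. Orthogonal complements of vectors of $L^*$ are taken in $L$, and similarly over $R_\p$.

We use the following consequences of Hensel's lemma and the theory of quadratic forms over finite fields.
\begin{itemize}
\item Passing to the orthogonal complement of one vector lowers the $\p$-rank by at most two.
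\item If the $\p$-rank is at least two, then $q$ represents every unit on $L_\p$. If it is at least three, then $L_\p$ contains a hyperbolic plane. If it is at least four, then $L_\p$ contains a unimodular sublattice of rank four.
\item If $Z$ is unimodular of rank four over $R_\p$, and $z\in Z$ has $q(z)$ a unit, then $Z\cap z^\perp$ contains a hyperbolic plane.
\end{itemize}
For the last fact at $\p=2$, note that the reduction of $z^\perp$ is the sum of its radical, spanned by $z$, and a nondegenerate plane. Adding multiples of $z$ to a basis of this plane makes both basis vectors isotropic.

A tuple in $L_\p^*$ is \emph{primitive} if it is linearly independent in $L_\p^*/\p L_\p^*$. It is \emph{free} if, in addition, its orthogonal complement contains a hyperbolic plane. Both are open conditions. A tuple in $L^*$ is primitive if it is primitive at every $\p$.

Fix a primitive vector $v\in L^*$ and put $N=(v,v)$. Define a complex $\X=\X(L,v)$ as follows.
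\begin{itemize}
\item Its vertices are the primitive $u\in v+L$ with $(u,u)=N$.
\item Its edges are the primitive pairs of vertices $u,u'$ with $(u,u')=N-1$.
\item Its triangles are the primitive triples of pairwise adjacent vertices.
\end{itemize}
Since $q(u-u')=N-(u,u')$, the endpoints of an edge differ by a root, whose reflection exchanges them. The group $\Gamma(L)$ acts on $\X$.

Define $\X_\p$ in the same way over $R_\p$. Let $\X_\sigma$ be the sphere $(u,u)=\sigma(N)$ in $L\otimes_\sigma\R$, where primitive means linearly independent. If $\sigma(N)>1/2$, two points of $\X_\sigma$ are adjacent when they make the angle $\arccos(1-1/\sigma(N))\in(0,\pi)$.

\begin{lemma}\label{local solve}
Let $(u_1,\dots,u_k)$ be free at $\p$, with $u_1\in\X_\p$, and let $b_i\in(u_1,u_i)+R_\p$ for $i\geq2$. Then $u_1$ has a neighbor $u$ such that $(u,u_i)=b_i$ for $i\geq2$ and $(u_1,\dots,u_k,u)$ is primitive. There are at least three such $u$ that are distinct modulo $\p$.
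\end{lemma}

\begin{proof}
Let $e,e'$ be a standard basis of a hyperbolic plane orthogonal to the $u_i$. By primitivity, there is $u_0\in u_1+L_\p$ with $(u_0,u_1)=N-1$ and $(u_0,u_i)=b_i$. We may assume that $u_0\perp e,e'$. Then $c=(N-(u_0,u_0))/2$ lies in $R_\p$. Take $u=u_0+\lambda e+\lambda^{-1}ce'$ for any unit $\lambda$.
\end{proof}

\begin{lemma}\label{global solve}
Let $u_1,\dots,u_k\in L^*$ be linearly independent, with indefinite orthogonal complement of rank at least four. Let $Q$ be the quadric given by $(u,u)=N$ and $(u,u_i)=b_i$, where $b_i\in F$. Suppose that we are given nonempty open sets $\Omega_\sigma$ and $\Omega_\p$ of points of $Q$ over $\sigma$ and over each $F_\p$. Assume that the points of $\Omega_\sigma$ are independent of the $u_i$, and that $\Omega_\p=Q(F_\p)\cap(v+L_\p)$ for almost all $\p$. Then some point of $Q(F)$ lies in all these sets.
\end{lemma}

\begin{proof}
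Orthogonal projection identifies $Q$ with a quadric $(x,x)=c$ in the complement, and $c\neq0$ by the condition at $\sigma$. It has an $F$-point by the Hasse--Minkowski theorem. An affine quadric of this kind in at least four variables, with a rational point, satisfies strong approximation away from any place where it is noncompact; see \cite[Theorem~7.12]{PR} and \cite[Appendix]{ER}. Apply this to the place $F\subset\R$.
\end{proof}

On $Q$, the Gram determinant of $(u_1,\dots,u_k,u)$ is a nonzero constant. This tuple is therefore automatically primitive at almost all $\p$. So Lemmas~\ref{local solve} and~\ref{global solve} together produce primitive tuples over $R$.

\begin{lemma}\label{transitive}
Suppose that $v^\perp$ is indefinite, has rank at least three, and has $\p$-rank at least two for all $\p$. Then $\Gamma(L)$ is transitive on the vertices of $\X(L,v)$.
\end{lemma}

\begin{proof}
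Let $u$ be a vertex. For $\eta\in L_\p$ with $q(\eta)$ a unit, the reflection
$$s_\eta(x)=x-q(\eta)^{-1}(x,\eta)\eta$$
acts trivially on $L_\p^*/L_\p$. If $q(v-u)$ is a unit, then $s_{v-u}$ sends $v$ to $u$. Otherwise, choose $\eta$ such that $q(\eta)(\eta,v)(\eta,u)$ is a unit. This is possible because a nonzero quartic form over a field with at least four elements takes a nonzero value. Then
$$q(s_\eta v-u)=q(v-u)+q(\eta)^{-1}(\eta,v)(\eta,u)$$
is a unit, and two reflections suffice. Composing with one or two reflections in vectors of $v^\perp$, we obtain a rotation $g_\p$ of spinor norm one that sends $v$ to $u$ and is trivial on $L_\p^*/L_\p$.

By Witt's theorem, some rotation $g_0$ over $F$ sends $v$ to $u$. The spinor norms of $v^\perp\otimes F$ are all the elements that are positive at $\sigma$ \cite[101:8]{OM}, so we may assume that $g_0$ has spinor norm one. For almost all $\p$ we can take $g_\p=g_0$. Strong approximation for the spinor kernel of $v^\perp$ \cite[104:4]{OM} gives an element $h$ approximating the $g_0^{-1}g_\p$. Then $g_0h\in\Gamma(L)$ sends $v$ to $u$.
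\end{proof}

\subsection{Connectedness and simple connectedness}
We use the following observation. Only finitely many $s\in N+R$ satisfy both $|s|\leq|N|$ and $|\sigma(s)|\leq\sigma(N)$. Call these values \emph{exceptional}. Two vertices whose inner product is not exceptional span a plane of signature $(1,1)$.

\begin{proposition}\label{connected}
Suppose that $L$ has rank at least six and signature $(l_+,l_-)$ with $l_\pm\geq2$. Suppose that $v^\perp$ has $\p$-rank at least four for all $\p$, and that $\sigma(N)>1/2$. Then $\X$ is connected.
\end{proposition}

\begin{proof}
Fix a vertex $u$. We join $v$ to $u$.

\emph{Step 1. For every $\p$, there is a walk of length two in $\X_\p$ from $v$ to a vertex $w$ such that the pair $w,u$ is free.}

Write $L_\p=Z\perp Z'$, where $Z\subset v^\perp$ is unimodular of rank four. Let $x_Z$ denote the $Z$-component of $x\in L_\p^*$. If $q(x_Z)$ is a unit, then the pair $v,x$ is free. So if $q(u_Z)$ is a unit, we take $w=v$, going to a neighbor and back.

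Suppose that $q(u_Z)\equiv0$. We look for $\theta=\theta_Z+\theta'\in Z\perp Z'$ such that $q(\theta)$, $q(\theta_Z)$ and $q((s_\theta u)_Z)$ are units. With $\mu=(\theta,u)/q(\theta)$, we have
\begin{equation}\label{move}
q((s_\theta u)_Z)\equiv-\mu(\theta_Z,u_Z)+\mu^2q(\theta_Z).
\end{equation}

Assume first that $(\theta',u)$ is a unit for some $\theta'\in Z'$. Choose $\theta_Z$ with $(\theta_Z,u_Z)\equiv0$ and $q(\theta_Z)$ a unit. Rescale $\theta_Z$ by a unit so that $q(\theta)$ is a unit; this is possible because the residue field has at least two nonzero squares. Then \eqref{move} is the unit $\mu^2q(\theta_Z)$.

Assume next that $u\equiv0$ on $Z'$. Then $u_Z\not\equiv0$. The vector $v-u\in L_\p$ pairs nontrivially with $Z'$ modulo $\p$, since $v$ does. Hence there is $\theta'\in Z'$ with $q(\theta')$ a unit. Choose $\theta_Z$ with $(\theta_Z,u_Z)\equiv1$. Adding multiples of $u_Z$ changes $q(\theta_Z)$ arbitrarily modulo $\p$, so we can make $q(\theta_Z)$ and $q(\theta)$ units. Now $\mu\equiv q(\theta)^{-1}$, and \eqref{move} is the unit $-\mu^2q(\theta')$.

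In both cases the pairs $v,\theta$ and $v,s_\theta u$ are free. By Lemma~\ref{local solve}, $v$ has a neighbor orthogonal to $\theta$. It is also a neighbor of $w=s_\theta v$, and the pair $w,u$ is free.

\emph{Step 2. Approximation of walks.}

Let $S$ consist of $2$ and the primes at which $L$ is not unimodular or $N$ is not a unit. For $\p\in S$, let $\Omega^0_\p$ be the set of $w\in\X_\p$ such that the pair $w,u$ is free. Let $\Omega^0_\sigma$ be a small punctured neighborhood of $u$ in $\X_\sigma$. We choose it so small that each of its points forms an independent triple with $u$ and a common neighbor, and has no exceptional inner product with $u$.

At each of these places, let $\Omega^j$ be the set of vertices having a neighbor in $\Omega^{j-1}$. When defining $\Omega^1_\sigma$, omit the points $x$ with $(x,u)=\pm\sigma(N-1)$. All the $\Omega^j$ are open, since isometries near the identity preserve the local complex and move a vertex to all nearby vertices. For large even $n$, we have $v\in\Omega^n$ at all these places. At $\p\in S$ this follows from Step~1. At $\sigma$ it holds because $\Omega^{j+2}_\sigma$ contains a neighborhood of $\Omega^j_\sigma$ of fixed radius, for $j\geq1$.

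Lemmas~\ref{local solve} and~\ref{global solve} now give, one vertex at a time, a walk $v=v_0,\dots,v_n=w$ in $\X$ with $v_i\in\Omega^{n-i}$ at these places. Here each $v_i^\perp$ is isometric to $v^\perp$, so local neighbors exist at all other primes.

In the last step we also require that $w\not\equiv\pm u$ at every $\p\notin S$. This is automatic unless $(v_{n-1},u)\equiv\pm(N-1)$. That happens for only finitely many $\p$, and for these we use the last assertion of Lemma~\ref{local solve}.

For $\p\notin S$, the pair $w,u$ is then primitive, and its complement has $\p$-rank at least three. So the pair is free at every prime. It spans a plane of signature $(1,1)$, whose complement is indefinite of rank at least four. The two lemmas give a common neighbor of $w$ and $u$.
\end{proof}

\begin{proposition}\label{simply connected}
Suppose that $L$ has signature $(l_+,l_-)$ with $l_+\geq6$ and $l_-\geq3$. Suppose that the orthogonal complement of every edge has $\p$-rank at least six for all $\p$, and that $1\leq\sigma(N)\leq2$. Then every closed walk in $\X$ is null-homotopic.
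\end{proposition}

\begin{proof}
Let $v_0,\dots,v_n$ be a walk with $1\leq n\leq5$. We show that it is homotopic, with fixed endpoints, to a walk of length four, and that it is null-homotopic if it is closed. Repeated shortening then proves the proposition.

\emph{Choice of an auxiliary vertex.} Put $M=v_0^\perp$, and let $M'\subset M$ be the orthogonal complement of all the $v_i$. It is primitive of corank at most five, whereas $M$ has $\p$-rank at least six. Hence $M'\to M^*/\p M^*$ is nonzero for every $\p$. By the theory of elementary divisors, there is $z\in M'$ with $(z,M)=R$. The pair $v_0,z$ is free at every prime.

Let $b$ be a unit of $R$ with $|\sigma(b)|$ small. Since $L$ has rank at least nine, there is a point $w_\sigma\in\X_\sigma$ that is orthogonal to all the $v_i$ and satisfies $(w_\sigma,z)=\sigma(b)$. Apply Lemma~\ref{local solve} to the pair $v_0,z$, and Lemma~\ref{global solve} to the single vector $z$. We obtain $w\in v+L$ with
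$$(w,w)=N,\qquad (w,z)=b,$$
which is close to $w_\sigma$ at $\sigma$ and has no exceptional inner product with any $v_i$. Since $(w,z)$ is a unit and $z\perp v_i$, the vector $w$ is a vertex, and every triple $w,v_i,v_{i+1}$ is primitive.

\emph{Common neighbors.} The complement of the triple $w,v_i,v_{i+1}$ has $\p$-rank at least four, so the triple is free at every prime. The complement is indefinite, because $w$ and $v_i$ span a plane of signature $(1,1)$.

Write $\nu=\sigma(N)$. Consider a vector of norm $\nu$ that has inner product $\nu-1$ with each of $w_\sigma,v_i,v_{i+1}$. Its components orthogonal to $\{w_\sigma,v_i,v_{i+1}\}$ and to $\{w_\sigma,v_i\}$ must have the norms
\begin{equation}\label{real bounds}
\nu-\frac{(\nu-1)^2}{\nu}-\frac{2(\nu-1)^2}{2\nu-1}>0,\qquad
\nu-\frac{2(\nu-1)^2}{\nu}>\frac12 ,
\end{equation}
respectively. These inequalities hold for $1\leq\nu\leq2$, and they persist when $w_\sigma$ is replaced by $w$. By the first one and Lemmas~\ref{local solve} and~\ref{global solve}, there is a common neighbor $u_i$ of $w,v_i,v_{i+1}$ such that the quadruple $w,v_i,v_{i+1},u_i$ is primitive.

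\emph{Filling quadrilaterals.} Let $u,u'$ be common neighbors of $w$ and $v_i$ such that the triples $w,v_i,u$ and $w,v_i,u'$ are primitive. Put $L'=\{w,v_i\}^\perp$. The projections $\bar u,\bar u'\in L'^*$ are primitive, have the same norm, and differ by an element of $L'$.

The lattice $L'$ has signature $(l_+-1,l_--1)$. The complement of $\bar u$ in $L'$ is the complement of $w$ in $\{v_i,u\}^\perp$, so its $\p$-rank is at least four. By the second inequality in \eqref{real bounds}, Proposition~\ref{connected} applies to $\X(L',\bar u)$.

A walk from $\bar u$ to $\bar u'$ lifts to a walk from $u$ to $u'$. Each edge of the lifted walk forms a triangle with $w$ and a triangle with $v_i$. Therefore the walks $w\,u\,v_i$ and $w\,u'\,v_i$ are homotopic.

Apply this to $u_{i-1}$ and $u_i$, and use the triangles $u_i\,v_i\,v_{i+1}$. The given walk is then homotopic to $v_0\,u_0\,w\,u_{n-1}\,v_n$. If $v_n=v_0$, one more application shows that it is null-homotopic.
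\end{proof}

\subsection{Adding a root}
Let $L=M\oplus R\delta$, where $\delta$ is a root with $(\delta,M)=R$, and put $E=M\cap\delta^\perp$. Let $v\in L^*$ satisfy $v\perp M$ and $(v,\delta)=1$. Then $1/N$ is the norm of the projection of $\delta$ to $M^\perp\otimes F$. The pair $v,v-\delta$ is an edge of $\X(L,v)$, with orthogonal complement $E$. Its Gram determinant is $2N-1$, so $\sigma(N)>1/2$.

\begin{proposition}\label{add root}
\begin{enumerate}
\item[(a)] Suppose that $L$ has rank at least six and $l_\pm\geq2$, that $M$ has $\p$-rank at least four for all $\p$, and that $E$ is indefinite. Then $\Gamma(L)$ is generated by $\Gamma(M)$ and $s_\delta$.
\item[(b)] Suppose moreover that $l_+\geq6$ and $l_-\geq3$, that $E$ has $\p$-rank at least six for all $\p$, and that $1\leq\sigma(N)\leq2$. Let $\alpha\in M$ be a root with $(\alpha,\delta)=1$ and $(\alpha,E)=R$. Let $G$ be generated by a subgroup $G'$ and an involution $\ts$. Let $\rho:G\to\Gamma(L)$ map $G'$ isomorphically onto $\Gamma(M)$, and $\ts$ to $s_\delta$. Assume that $\ts$ centralizes the lift of $\Gamma(E)$ in $G'$, and that $(\ts\ts_\alpha)^3=1$, where $\ts_\alpha\in G'$ lifts $s_\alpha$. Then $\rho$ is an isomorphism.
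\end{enumerate}
\end{proposition}

\begin{proof}
The stabilizer of $v$ is $\Gamma(M)$. The projections of the neighbors of $v$ to $M^*$ are primitive, have the same norm, and are congruent modulo $M$. By Lemma~\ref{transitive} applied to $M$, the group $\Gamma(M)$ is transitive on these neighbors, and the stabilizer of $v-\delta$ is $\Gamma(E)$. By Proposition~\ref{connected}, the group $\langle\Gamma(M),s_\delta\rangle$ is transitive on the vertices. This proves (a), and shows that $\Gamma(L)$ is transitive on oriented edges.

For (b), the vertices $v$, $s_\delta v=v-\delta$ and $s_\alpha s_\delta v=v-\delta+\alpha$ form a triangle. It is primitive because $(\alpha,E)=R$. Its complement is indefinite, of $\p$-rank at least four. By Lemma~\ref{transitive} applied to $E$, the group $\Gamma(L)$ is transitive on ordered triangles.

We use the standard coset graph, with vertex set $G/G'$ and edges $\{gG',g\ts G'\}$. It is connected, and $gG'\mapsto\rho(g)v$ maps it to the one-skeleton of $\X$. The group $G'$ is transitive on the neighbors of the coset $G'$, and the lift of $\Gamma(E)$ fixes $\ts G'$. So these neighbors correspond bijectively to the neighbors of $v$, and the map is a covering.

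The relation $\ts\ts_\alpha\ts=\ts_\alpha\ts\ts_\alpha$ shows that $G'$, $\ts G'$ and $\ts_\alpha\ts G'$ form a closed triangle. By transitivity, all lifts of all triangles are closed. By Proposition~\ref{simply connected}, the covering is trivial. Hence $\ker\rho\subset G'$, and $\ker\rho=1$.
\end{proof}

\subsection{The lattices $L_r$}

\begin{lemma}\label{rank five}
The group $\Gamma(L_5)$ is generated by $s_1,\dots,s_5$.
\end{lemma}

\begin{proof}
The roots
$$s_1s_3s_4s_3\delta_2=\delta_1+\delta_2-\tau^2\delta_3+\tau\delta_4,\qquad \delta_1,\qquad\delta_3,\qquad\delta_4$$
form, up to signs, a simple system of type $H_4$. No finite reflection group of rank four properly contains $W(H_4)$. So the roots of $L_4$ are exactly the roots of $H_4$, and their reflections generate $\langle s_1,\dots,s_4\rangle$.

As $L_4$ is unimodular, $L_5=L_4\perp Rz$, where $z$ is the projection of $\delta_5$ and $q(z)=d_3=-\tau$. A root $x+kz$ satisfies $\sigma(k)^2\leq\tau$. If $k\neq0$, this forces $|k|\geq1$. Indeed, otherwise $k$ has norm $\pm1$, so it is a unit, and $|\sigma(k)|\geq\tau$. The minimum is attained by $\delta_5$, which is conjugate under $W(H_4)$ to $z-\tau\theta$, where $\theta$ is the dominant root of $H_4$.

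The root $\theta$ is orthogonal to three simple roots. It has inner product $\tau^{-1}$ with the fourth, which is the end of the diagram away from the bond of order five. Thus Vinberg's algorithm \cite{Vin}, started at $z$, produces the compact Coxeter simplex $[5,3,3,3]$. This simplex is therefore a chamber for the group generated by all root reflections. Its diagram has no symmetry, so $\Gamma(L_5)$ is generated by the reflections in its walls.
\end{proof}

Call a basis of roots \emph{good} if its first six members have the Gram matrix of $L_6$, and each later member has unit inner product with some earlier one.

\begin{lemma}\label{good}
If $L$ has a good basis, then $\Gamma(L)$ is generated by the reflections in this basis.
\end{lemma}

\begin{proof}
Start from Lemma~\ref{rank five} and apply Proposition~\ref{add root}(a) repeatedly. At each step $M$ contains the unimodular lattice $L_4$, and the new lattice contains $L_6$, of signature $(4,2)$. At the first step $N<0$, so $E$ has signature $(3,1)$. At later steps $E$ contains a sublattice of $L_6$ of corank at most one, so it is again indefinite.
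\end{proof}

This proves Proposition~\ref{generation}.

\begin{proof}[Proof of Proposition~\ref{presentation}]
The lattices $L_9$ and $L_{10}$ have negative index two, so we pass from $L_8$ to $L_{11}$ by a different route. Consider the root
$$f=-s_{10}s_{11}s_{10}\delta_9=-\delta_9+\tau^2\delta_{10}-\tau\delta_{11}.$$
It is orthogonal to $L_6$. Its inner products with $\delta_7,\delta_8,\delta_9,\delta_{10}$ are $-1,\ 1,\ \tau^{-1},\ 1$. Put
$$
M_8=L_8,\qquad M_9=M_8+Rf,\qquad M_{10}=M_9+R\delta_9,\qquad M_k=L_k\quad(k\geq11).
$$
Since $\tau$ is a unit, $M_{11}=M_{10}+R\delta_{10}$.

We apply Proposition~\ref{add root}(b) to $M_{k-1}\subset M_k$ with the data below. The fourth column lists roots that extend $\delta_1,\dots,\delta_6$ to a basis of $E$.
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|l|c}
k&\delta&\alpha&\text{rest of a basis of }E&N\\\hline
9&f&\delta_8&s_8s_6s_5s_6\delta_7&-1/\tau\\
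10&\delta_9&\delta_7&s_7\delta_8,\quad s_fs_8\delta_7&4\tau/(4\tau+1)\\
11&\delta_{10}&\delta_8&\delta_7,\quad s_8\delta_9,\quad s_8f&2+1/(2\tau)\\
\geq12&\delta_k&\delta_{k-2}&\delta_7,\dots,\delta_{k-3},\quad s_{k-2}\delta_{k-1}&\text{see below}
\end{array}
$$
Explicitly,
\begin{gather*}
s_8s_6s_5s_6\delta_7=\delta_8+\delta_7-\tau^2\delta_6+\tau\delta_5,\qquad
s_fs_8\delta_7=\delta_7-\tau\delta_8+\tau^2f,\\
s_8f=f-\delta_8,\qquad s_j\delta_{j+1}=\delta_{j+1}-\tau\delta_j .
\end{gather*}
In each row the listed roots are orthogonal to $\delta$. Together with $\delta_1,\dots,\delta_6$ and $\alpha$, they form a basis of $M_{k-1}$, and $(\alpha,\delta)=1$. So we do obtain a basis of $E$.

These bases are good. Indeed, $s_8s_6s_5s_6\delta_7$ has unit inner product with $\delta_3$, $s_fs_8\delta_7$ with $\delta_5$, $s_8f$ with $\delta_6$, and $s_j\delta_{j+1}$ with $\delta_{j-2}$. If $\alpha=\delta_j$, then $\delta_{j-2}\in E$, so $(\alpha,E)=R$.

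The $\p$-rank of $E$ is at least six. For $\p\neq\sqrt5$ this holds because $E\supset L_6$. For $\p=\sqrt5$ it holds because $E\supset L_8\cap\delta^\perp$ and $L_8$ is unimodular at $\p$.

To compute $N$, use $d_5=1/2$. The projections of $f,\delta_9,\delta_{10}$ to $L_8^\perp\otimes F$ have the Gram matrix
$$
\begin{pmatrix}-\tau&-1/2&-\tau/2\\-1/2&1&\tau/2\\-\tau/2&\tau/2&1\end{pmatrix}.
$$
Its leading minors are $-\tau$, $-\tau-1/4$ and $-\tau/2$, which gives the first three values of $N$. For $k=12,\dots,16$, formula \eqref{pivots} gives
$$N=-2\tau,\qquad\frac1{2\tau^2},\qquad\frac2{\sqrt5\,\tau},\qquad\frac{\sqrt5}{2\tau},\qquad 2 .$$
To two decimal places, the values of $\sigma(N)$ for $k=9,\dots,16$ are
$$1.62,\quad1.68,\quad1.19,\quad1.24,\quad1.31,\quad1.45,\quad1.81,\quad2 ,$$
the last being exact. All lie in $[1,2]$. Also $M_9$ has signature $(6,3)$, so $l_+\geq6$ and $l_-\geq3$ at every step.

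It remains to check the relations in $G$. Let $\ts_f\in\langle\ts_9,\ts_{10},\ts_{11}\rangle$ be the lift of $s_f$. Define
$$G_8=\langle\ts_1,\dots,\ts_8\rangle,\qquad G_9=\langle G_8,\ts_f\rangle,\qquad G_{10}=\langle G_9,\ts_9\rangle,$$
and $G_k=\langle\ts_1,\dots,\ts_k\rangle$ for $k\geq11$. The reflections $s_9$ and $s_f$ generate the dihedral group $\langle s_9,\ s_{10}s_{11}s_{10}\rangle$ of order $10$. By hypothesis (i), it follows that $G_{11}=\langle G_{10},\ts_{10}\rangle$.

We prove by induction that $\rho:G_k\to\Gamma(M_k)$ is an isomorphism. For $k=8$, this is hypothesis (i) together with Proposition~\ref{generation}. Let $\ts$ be the new generator at step $k$. By Lemma~\ref{good}, the lift of $\Gamma(E)$ in $G_{k-1}$ is generated by the lifts of the reflections in the basis above.

For $9\leq k\leq12$, the element $\ts$ lies in $\langle\ts_9,\dots,\ts_{12}\rangle$, so it commutes with $\ts_1,\dots,\ts_4$ by (ii). The other generators of the lift of $\Gamma(E)$, and the lift of $s_\alpha$, are given by the words in the table. They lie in $\langle\ts_5,\dots,\ts_{12}\rangle$, as does $\ts$. On this subgroup $\rho$ is injective, so the required relations follow from the same relations among reflections.

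For $k\geq13$, the element $\ts=\ts_k$ commutes with $\ts_1,\dots,\ts_{k-4}$ by (ii). The remaining relations involve only $\ts_{k-3},\dots,\ts_k$, and they follow from (i) in the same way.

Proposition~\ref{add root}(b) now completes the induction, and $G=G_r$.
\end{proof}

\end{document}
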